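\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{barrier}{Barrier}
\newtheorem{example}{Example}

\title[Lipschitz Regularity of Special Lagrangian Potentials]{Lipschitz Regularity of Special Lagrangian Potentials in $\R^n$ with Arbitrary Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every continuous viscosity solution of the special Lagrangian equation is locally Lipschitz, in every dimension and for every phase. This answers a question of Mooney--Savin. The result also holds when the Lagrangian angle is only confined to an interval of length less than $\pi$, and for graphical Lagrangian mean curvature flow. The proof uses a two-point barrier similar in form to the potentials of the cohomogeneity-two special Lagrangians of Su--Wood.

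We also determine, for each phase, the sharp size of small-scale oscillation below which an interior gradient estimate holds. For phase zero in $\R^n$ it equals $\tan\frac{\pi}{2(n-1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Special Lagrangian submanifolds were introduced by Harvey--Lawson \cite{HL82} as a class of volume minimisers in $\C^n$. The graph of a gradient $Du$ is special Lagrangian when its potential solves
\begin{equation}\label{eq-sl}
    F(D^2u) := \sum_{k=1}^n \arctan\lambda_k(D^2u) = \Theta
\end{equation}
for a constant \emph{phase} $\Theta\in(-\frac{n\pi}{2},\frac{n\pi}{2})$, where the $\lambda_k$ are the eigenvalues. For every phase, the Dirichlet problem on a ball has a unique continuous viscosity solution \cite{HL09}. The regularity of this solution is a basic question about the equation.

If $|\Theta|\geq (n-2)\frac{\pi}{2}$, then solutions are analytic, by the estimates of Warren--Yuan \cite{WY10} and Wang--Yuan \cite{WY14}. In the remaining \emph{subcritical} range they need not be. Singular $C^{1,\alpha}$ solutions were found by Nadirashvili--Vl\u{a}du\c{t} \cite{NV10} and Wang--Yuan \cite{WY13}, and singular $C^{1,1}$ solutions by Bhattacharya--Orriols--Skorobogatova \cite{BOS26}. Mooney--Savin \cite{MS24} constructed Lipschitz solutions that are not $C^1$, and asked whether the gradient of a viscosity solution must at least be locally bounded. Recently Fan--Li--Wang \cite{FLW26} showed that at subcritical phase there is no interior gradient or H\"older estimate in terms of $\sup|u|$. Their examples are smooth and fail to be equicontinuous, so they do not decide the question for an individual solution.

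In this paper, we answer the question affirmatively, and we find the exact point at which the gradient estimate breaks down. Su--Wood \cite{SW25} construct symmetric special Lagrangians and translators from a pair of plane curves, by separating the Lagrangian angle into one contribution from each curve. We show that the angle of an \emph{arbitrary} solution separates in a similar way at points where it is touched by the following function.

\begin{barrier}\label{bar-1}
    Given $x_0\in\R^n$ and constants $A,K,L>0$, define
    \begin{equation}\label{eq-barrier}
        W(x,y) := A|x-x_0|^2+\psi(|x-y|),\qquad \psi(t):=Lt-\tfrac{K}{2}t^2.
    \end{equation}
\end{barrier}

The argument does not require a constant angle, and we state the result for two more general problems. The first is the \emph{almost-calibrated} condition
\begin{equation}\label{eq-ac}
    \theta_-\leq F(D^2u)\leq\theta_+,\qquad\text{where } 0\leq\theta_+-\theta_-<\pi .
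\end{equation}
The second is the equation $F(D^2u)=\theta(x,u,Du)$. We call $\theta:\Omega\times\R\times\R^n\to\R$ \emph{admissible} if for each compact $E\subset\Omega\times\R$ there is a nondecreasing function $m$ with $m(0^+)=0$ such that
\begin{equation}\label{eq-admissible}
    |\theta(x,z,q)-\theta(y,w,p)|\leq m\big(|x-y|(1+|p|)+|z-w|+|q-p|\big)
\end{equation}
for all $(x,z),(y,w)\in E$ and $p,q\in\R^n$.

\begin{theorem}\label{thm-main}
    Let $n\geq2$, let $\Omega\subset\R^n$ be open, and let $u\in C(\Omega)$. Then $u$ is locally Lipschitz if it satisfies either of the following in the viscosity sense:
    \begin{itemize}
        \item[a)] the inequalities \eqref{eq-ac};
        \item[b)] the equation $F(D^2u)=\theta(x,u,Du)$, with $\theta$ admissible.
    \end{itemize}
    In particular, every viscosity solution of \eqref{eq-sl} is locally Lipschitz.
\end{theorem}

By \cite{MS24}, Lipschitz cannot be improved to $C^1$. The number $\pi$ in \eqref{eq-ac} is also optimal, since every continuous function of $x_1$ alone satisfies $|F(D^2u)|\leq\frac\pi2$ in the viscosity sense.

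To state the quantitative version, we need one definition. The \emph{critical jump} $A_*=A_*(n,\theta_-,\theta_+)$ is the infimum of those $A>0$ for which there exist $y_1,\ldots,y_{n-1}\in\R$ with
\begin{equation}\label{eq-jump}
    \sum_{k=1}^{n-1}\arctan y_k<\theta_+-\frac\pi2,\qquad \sum_{k=1}^{n-1}\arctan(y_k+2A)>\theta_-+\frac\pi2 .
\end{equation}
If there is no such $A$, we set $A_*=\infty$. We will see that $A_*$ is always positive.

\begin{theorem}\label{thm-estimate}
    Let $0<a<A_*$. There exist $r\in(0,\frac12)$ and $C>0$, depending only on $n$, $\theta_\pm$ and $a$, with the following property. If $u\in C(B_1)$ satisfies \eqref{eq-ac} in the viscosity sense, and for some $\rho\in(0,r]$
    \begin{equation}\label{eq-smallosc}
        |u(x)-u(y)|\leq a\quad\text{whenever } x,y\in B_1 \text{ and } |x-y|\leq\rho,
    \end{equation}
    then $\Lip(u;B_r)\leq a/\rho+C\rho$.
\end{theorem}

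\begin{theorem}\label{thm-sharp}
    Let $n\geq3$ and $|\Theta|<(n-2)\frac\pi2$. Then $A_*=A_*(n,\Theta,\Theta)$ is finite, and:
    \begin{itemize}
        \item[a)] For each $a>A_*$ there exist $\rho>0$ and a bounded sequence of viscosity solutions of \eqref{eq-sl} in $B_1$ which satisfy \eqref{eq-smallosc} and are not equicontinuous at $0$.
        \item[b)] If $\Theta=0$, there is a family of viscosity solutions with $\osc_{B_1}u\leq A_*$ which is not equicontinuous in any neighbourhood of $0$.
    \end{itemize}
\end{theorem}

The following examples illustrate these results.

\begin{example}\label{ex-zero}
    For $\Theta=0$ and $n\geq 3$ we have $A_*=\tan\frac{\pi}{2(n-1)}$. The solutions with $\osc_{B_1}u\leq a$ are therefore uniformly Lipschitz near $0$ if and only if $a<\tan\frac{\pi}{2(n-1)}$. For $n=3$ the threshold is $1$. This is exactly the oscillation of the rotating saddles $\frac12\re\big(e^{iNx_3}(x_1+ix_2)^2\big)$ on which \cite{FLW26} is based.
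\end{example}

\begin{example}
    If $\theta_-\geq(n-2)\frac\pi2$, then $A_*=\infty$, and Theorem \ref{thm-estimate} bounds the gradient near $0$ in terms of $n$, $\theta_\pm$ and $\osc_{B_1} u$. No regularity of the angle is needed. An estimate of this kind was proved for constant angle in \cite{WY10}. Bhattacharya--Mooney--Shankar \cite{BMS} proved one for $C^2$ angle, and for less regular angle under further hypotheses.
\end{example}

\begin{example}
    Every continuous function $\theta(x,u)$ is admissible. So are $\theta=c+v\cdot x+w\cdot Du$ and $\theta=c\,(x\cdot Du-2u)$. Theorem \ref{thm-main} therefore applies to graphical Lagrangian translators, shrinkers and expanders.
\end{example}

We also treat the potential equation $\partial_tu=F(D^2u)$ of Lagrangian mean curvature flow, which has a viscosity solution for all continuous initial data on $\R^n$ \cite{CP09}. Theorem \ref{thm-flow} shows that this solution becomes locally Lipschitz in space instantly.

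The comparison of $u(x)-u(y)$ with a concave function of $|x-y|$, localised by a small quadratic term, is the method of Ishii--Lions \cite{IL90}. It usually relies on a lower bound for the ellipticity, which \eqref{eq-sl} does not have; Lemma \ref{lem-split} takes its place. Other related work includes Mooney's exclusion of a natural class of homogeneous non-Lipschitz models \cite{M24}, and the regularity theory of Mooney--Shankar \cite{MSh25} and Fan \cite{F26} for semi-convex solutions, which are Lipschitz from the outset. Savin's theorem \cite{Sav07} gives smoothness where a solution is within $\varepsilon r^2$ of a quadratic solution on a ball of radius $r$, but continuity does not supply that hypothesis. To our knowledge, Theorem \ref{thm-main} is new for every subcritical phase.

\subsection*{Interpretation of the Barrier}

Following Castro--Lerma \cite{CL12, CL14}, Su--Wood associate to plane curves $\gamma,\xi$ an $\SO(n-1)$-invariant Lagrangian in $\C^n$. Up to a constant, its angle is
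\[
    \big(\arg\gamma'+(n-2)\arg\gamma\big)+\big(\arg\xi'+(n-2)\arg\xi\big).
\]
Take $\gamma$ to be the profile curve of a Lawlor neck \cite{L89} and $\xi$ to be a line. The result is \cite[Example 4]{SW25}, which goes back to Joyce \cite{J01}. In Section \ref{sec-graphs} we write it as the gradient graph of a potential
\[
    U(x',x_n)=\tfrac12\tan\varphi(x_n)\,|x'|^2+h(x_n),\qquad\text{with}\quad (n-1)\varphi+\arctan h''=\Theta .
\]
As $x_n$ increases, the angle $\arctan h''$ of the profile falls by $\pi$, and the $n-1$ transverse directions rotate to compensate. Shrinking the neck compresses this transition into a thin layer, across which $U$ jumps by a definite multiple of $|x'|^2$.

Barrier \ref{bar-1} tests for a jump that is sufficiently convex in the transverse directions. It has the same separated form as $U$, a quadratic term plus a profile, with $|x-y|$ in the role of $x_n$. In Section \ref{sec-split} we show that, at a touching point, the profile forces the angles at $x$ and $y$ to differ by almost $\pi$, while the quadratic term can make up at most $2(n-1)\arctan A$. For a continuous solution $A$ may be taken small, and this proves the estimates of Section \ref{sec-estimates}. The potentials $U$ themselves are used in Section \ref{sec-sharp} to prove sharpness at the threshold.

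\section{Preliminaries}

Throughout, $n\geq2$ and $x=(x',x_n)\in\R^{n-1}\times\R$. For a symmetric matrix $X$ we write $X[\xi]:=\langle X\xi,\xi\rangle$, and we order its eigenvalues as $\lambda_1(X)\leq\cdots\leq\lambda_n(X)$. The function $F$ is strictly increasing and odd, and $|F(X+\delta I)-F(X)|\leq n|\delta|$.

\subsection{Viscosity Solutions}

A continuous function $u$ satisfies $F(D^2u)\geq\theta(x,u,Du)$ in the \emph{viscosity sense} if this inequality holds at $x$ for every $C^2$ function touching $u$ from above at $x$. The opposite inequality is defined by touching from below, and a \emph{viscosity solution}, which is continuous by definition, satisfies both.

We denote the closed second-order semijets by $\overline J^{2,\pm}u(x)$, as in \cite{CIL92}. The two inequalities imply, respectively,
\begin{align*}
    F(X)&\geq\theta(x,u(x),q)\quad\text{for }(q,X)\in\overline J^{2,+}u(x),\\
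    F(Y)&\leq\theta(y,u(y),p)\quad\text{for }(p,Y)\in\overline J^{2,-}u(y).
\end{align*}
Solutions of $\partial_tu=F(D^2u)$ are defined analogously. We use the theorem of sums in the following form.

\begin{theorem}[{\cite[Theorems 3.2 and 8.3]{CIL92}}]\label{thm-sums}
    Let $u$ be continuous, and suppose that $u(x)-u(y)-W(x,y)$ has a local maximum at an interior point $(x,y)$ near which $W$ is smooth. Then for each $\delta>0$ there exist symmetric matrices $X,Y$ with $(D_xW,X)\in\overline J^{2,+}u(x)$ and $(-D_yW,Y)\in\overline J^{2,-}u(y)$, such that
    \begin{equation}\label{eq-sums}
        X[\xi]-Y[\eta]\leq D^2W[(\xi,\eta)]+\delta\big(|\xi|^2+|\eta|^2\big)\quad\text{for all }\xi,\eta\in\R^n.
    \end{equation}

    Suppose instead that $u$ is a viscosity solution of $\partial_tu=F(D^2u)$, and that $u(x,t)-u(y,t)-W(x,y,t)$ has a local maximum at an interior point near which $W$ is smooth. Then for each $\delta>0$ there exist $X,Y$ satisfying \eqref{eq-sums}, where $D^2W$ is the spatial Hessian, such that $\partial_tW\leq F(X)-F(Y)$.
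\end{theorem}

The extra hypothesis of \cite[Theorem 8.3]{CIL92}, a bound on the time components of the jets, holds here because $F$ is bounded.

\subsection{The Dirichlet Problem}

The following result is needed only for Theorem \ref{thm-sharp}.

\begin{theorem}[Harvey--Lawson \cite{HL09}]\label{thm-dirichlet}
    Let $|\Theta|<\frac{n\pi}{2}$.
    \begin{itemize}
        \item If $D$ is a bounded domain and $v,w\in C(\overline D)$ satisfy $F(D^2v)\geq\Theta\geq F(D^2w)$ in the viscosity sense, then $v-w$ attains its maximum on $\partial D$.
        \item For each $g\in C(\partial B_1)$ there is a unique viscosity solution $u\in C(\overline B_1)$ of \eqref{eq-sl} with boundary values $g$.
    \end{itemize}
\end{theorem}

\section{Cohomogeneity-Two Special Lagrangian Graphs}\label{sec-graphs}

We first describe the model solutions, and then establish the properties of $A_*$.

\subsection{The Ansatz as a Graph}

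Let $n\geq3$, $|\Theta|<(n-2)\frac\pi2$ and $\mu>0$. The angles $\varphi_\pm:=(\Theta\pm\frac\pi2)/(n-1)$ then lie in $(-\frac\pi2,\frac\pi2)$. For $\varphi\in(\varphi_-,\varphi_+)$ define
\[
    \ell(\varphi):=\mu\,\big(\cos((n-1)\varphi-\Theta)\big)^{-\frac{1}{n-1}},\qquad s(\varphi):=\int_{\Theta/(n-1)}^{\varphi}\ell(\sigma)^2\,d\sigma .
\]
The curve $\gamma=\ell e^{i\varphi}$ is a Lawlor neck profile. The function $s$ is a diffeomorphism onto an open interval $I_\mu$ containing $0$, and we regard $\varphi$ and $\ell$ as functions of $s\in I_\mu$.

Apply the Ansatz of \cite{SW25} to $\gamma$ and a line, and multiply the last coordinate by $i$. This gives the submanifold
\[
    \Big\{\Big(t\,\gamma\,\omega,\; s+\tfrac i2\big(t^2-\ell^2\big)\Big)\;:\; s\in I_\mu,\ t\geq0,\ \omega\in S^{n-2}\Big\}\subset\C^{n-1}\times\C ,
\]
which is the gradient graph of the function in the next proposition. We verify the equation directly.

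\begin{proposition}\label{prop-model}
    The function
    \begin{equation}\label{eq-U}
        U_\mu(x):=\tfrac12\tan\varphi(x_n)\,|x'|^2+h(x_n),\qquad h(s):=-\frac12\int_0^s\ell^2\,ds,
    \end{equation}
    is a smooth solution of \eqref{eq-sl} on $\R^{n-1}\times I_\mu$.
\end{proposition}

\begin{proof}
    Write $\tau:=\tan\varphi$ and $\zeta:=\tan((n-1)\varphi-\Theta)$, and let primes on functions denote $d/ds$. Since $d\ell/d\varphi=\zeta\ell$ and $\varphi'=\ell^{-2}$, we have
    \[
        h''=-\zeta,\qquad \tau'=(1+\tau^2)\ell^{-2},\qquad \tau''=2\tau'(\tau-\zeta)\ell^{-2}.
    \]
    Taking a Schur complement gives
    \begin{align*}
        \det(I+iD^2U_\mu)&=(1+i\tau)^{n-1}\Big(1+ih''+\Big(\frac{i\tau''}{2}+\frac{(\tau')^2}{1+i\tau}\Big)|x'|^2\Big)\\
        &=(1+i\tau)^{n-1}\,(1-i\zeta)\,\big(1+\tau'\ell^{-2}|x'|^2\big).
    \end{align*}
    The last factor is positive, so $F(D^2U_\mu)\equiv\Theta$ modulo $2\pi$. At $x'=0$ the Hessian is diagonal and $F(D^2U_\mu)=(n-1)\varphi-\arctan\zeta=\Theta$. The result follows by continuity.
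\end{proof}

\begin{remark}\label{rem-layer}
    For fixed $\varphi$, the number $s$ is proportional to $\mu^2$ and $h$ is proportional to $\mu^4$. As $\mu\to0$, the potential $U_\mu$ therefore develops a jump of size $\frac12(\tan\varphi_+-\tan\varphi_-)|x'|^2$ across $\{x_n=0\}$. Condition \eqref{eq-jump} describes the same transition when the $n-1$ transverse directions are allowed to start at different angles.
\end{remark}

\subsection{The Critical Jump}

For $A>0$ and $\beta\in(-\frac\pi2,\frac\pi2)$ define
\[
    T_A(\beta):=\arctan(\tan\beta+2A),
\]
and set $T_A(\pm\frac\pi2):=\pm\frac\pi2$. This function is continuous on $[-\frac\pi2,\frac\pi2]$. The difference $\arctan(y+2A)-\arctan y$ is largest at $y=-A$, so
\begin{equation}\label{eq-rotation}
    0\leq T_A(\beta)-\beta\leq2\arctan A .
\end{equation}

\begin{proposition}\label{prop-jump}
    Let $\Lambda:=\theta_+-\theta_-\in[0,\pi)$, and interpret $\tan\frac\pi2$ as $\infty$.
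    \begin{itemize}
        \item[a)] $A_*\geq\tan\frac{\pi-\Lambda}{2(n-1)}$, with equality if $\theta_-=-\theta_+$.
        \item[b)] $A_*=\infty$ if $\theta_-\geq(n-2)\frac\pi2$ or $\theta_+\leq-(n-2)\frac\pi2$.
        \item[c)] If $\theta_\pm=\Theta$ is subcritical, then $A_*\leq\frac12(\tan\varphi_+-\tan\varphi_-)<\infty$.
        \item[d)] If $0<A<A_*$, there exists $\varepsilon>0$ such that no $\beta\in[-\frac\pi2,\frac\pi2]^{n-1}$ satisfies
        \begin{equation}\label{eq-almostjump}
            \sum_{k=1}^{n-1}\beta_k\leq\theta_+-\frac\pi2+\varepsilon\quad\text{and}\quad\sum_{k=1}^{n-1}T_A(\beta_k)\geq\theta_-+\frac\pi2-\varepsilon .
        \end{equation}
    \end{itemize}
\end{proposition}

\begin{proof}
    Subtracting the two inequalities in \eqref{eq-jump} and using \eqref{eq-rotation} gives $2(n-1)\arctan A>\pi-\Lambda$. Conversely, if this holds and $\theta_-=-\theta_+$, then $y_k=-A$ satisfies \eqref{eq-jump}. This proves a). Part b) holds because both sums in \eqref{eq-jump} have modulus less than $(n-1)\frac\pi2$. For c), let $2A>\tan\varphi_+-\tan\varphi_-$ and take every $y_k$ slightly smaller than $\tan\varphi_-$.

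    Suppose that d) fails. By compactness, some $\beta$ satisfies \eqref{eq-almostjump} with $\varepsilon=0$. Then $\sum_k(T_A(\beta_k)-\beta_k)\geq\pi-\Lambda>0$, so some $\beta_j$ lies in the open interval $(-\frac\pi2,\frac\pi2)$. Choose $A'\in(A,A_*)$. Replacing $A$ by $A'$ makes the second inequality strict, and decreasing $\beta_j$ slightly makes both strict. We may then move any $\beta_k=\pm\frac\pi2$ slightly into the open interval. The numbers $y_k=\tan\beta_k$ now satisfy \eqref{eq-jump} for $A'$, which contradicts $A'<A_*$.
\end{proof}

\section{Separation of the Lagrangian Angle}\label{sec-split}

We now show that, wherever Barrier \ref{bar-1} touches, the Lagrangian angles separate as they do for $U_\mu$. One eigendirection contributes almost $\pm\frac\pi2$, and the other $n-1$ are related by the rotation $T_A$. No equation is assumed in this section.

\begin{proposition}\label{prop-twopoint}
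    Let $u\in C(\Omega)$ and $\overline B_{R+\rho}(x_0)\subset\Omega$. Let $K>2A>0$ and $0<a\leq AR^2$, and suppose that $|u(x)-u(y)|\leq a$ for all $x,y\in\overline B_{R+\rho}(x_0)$ with $|x-y|\leq\rho$. Set
    \[
        L:=\frac a\rho+\frac{K\rho}{2},\qquad \kappa:=\frac{n+1}{K-2A}.
    \]
    Suppose that $u(x_0)-u(y_0)>L|x_0-y_0|$ for some $y_0\in\overline B_\rho(x_0)$.

    Then there exist points $x,y$ with $|x-x_0|<R$ and $0<|x-y|<\rho$, a vector $p$ with $|p|\leq L$, jets
    \[
        \big(p+2A(x-x_0),X\big)\in\overline J^{2,+}u(x),\qquad (p,Y)\in\overline J^{2,-}u(y),
    \]
    and angles $\beta_1,\ldots,\beta_{n-1}\in(-\frac\pi2,\frac\pi2)$ such that
    \begin{equation}\label{eq-split}
        F(Y)\geq\sum_{k=1}^{n-1}\beta_k+\frac\pi2-\kappa,\qquad F(X)\leq\sum_{k=1}^{n-1}T_A(\beta_k)-\frac\pi2+\kappa .
    \end{equation}
    In particular, by \eqref{eq-rotation},
    \begin{equation}\label{eq-gap}
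        F(Y)-F(X)\geq\pi-2(n-1)\arctan A-2\kappa .
    \end{equation}
\end{proposition}

The main step is the following statement about matrices. It says that concavity of the profile shifts the ordering of the eigenvalues by one place.

\begin{lemma}\label{lem-split}
    Let $K>2A>0$, let $e$ be a unit vector, and let $X,Y$ be symmetric matrices such that
    \begin{equation}\label{eq-matrix}
        X[\eta+te]-Y[\eta]\leq2A|\eta+te|^2-Kt^2\quad\text{for all }\eta\in\R^n,\ t\in\R.
    \end{equation}
    Set $\beta_k:=\arctan(\lambda_{k+1}(X)-2A)$ for $1\leq k\leq n-1$. Then
    \[
        F(Y)\geq\sum_{k=1}^{n-1}\beta_k+\frac\pi2-\frac nK,\qquad F(X)\leq\sum_{k=1}^{n-1}T_A(\beta_k)-\frac\pi2+\frac{1}{K-2A}.
    \]
\end{lemma}

\begin{proof}
    Taking $(\eta,t)=(0,1)$ and $(\eta,t)=(e,-1)$ in \eqref{eq-matrix} gives
    \[
        \lambda_1(X)\leq X[e]\leq-(K-2A),\qquad \lambda_n(Y)\geq Y[e]\geq K .
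    \]
    Recall that $\arctan z\geq\frac\pi2-\frac1z$ for $z>0$. Since $T_A(\beta_k)=\arctan\lambda_{k+1}(X)$, the bound on $F(X)$ follows. We also obtain $\arctan\lambda_n(Y)\geq\frac\pi2-\frac1K$. The bound on $F(Y)$ will therefore follow from
    \begin{equation}\label{eq-interlace}
        \beta_k\leq\arctan\lambda_k(Y)+\frac1K,\qquad 1\leq k\leq n-1 .
    \end{equation}

    Write $\lambda:=\lambda_k(Y)$. If $\lambda\geq K$, then the right-hand side of \eqref{eq-interlace} is at least $\frac\pi2$, and there is nothing to prove. Assume that $\lambda<K$, and let $V$ be the span of the first $k$ eigenvectors of $Y$. Then $Y[\eta]\leq\lambda|\eta|^2$ on $V$. As $Y[e]\geq K>\lambda$, we have $e\notin V$, so $V\oplus\R e$ has dimension $k+1$.

    Let $\xi=\eta+te$ with $\eta\in V$. Using \eqref{eq-matrix} and then maximising a quadratic in $t$,
    \begin{align*}
        X[\xi]-2A|\xi|^2&\leq\lambda|\xi-te|^2-Kt^2\\
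        &=\lambda|\xi|^2-2\lambda t\langle\xi,e\rangle-(K-\lambda)t^2\\
        &\leq\lambda|\xi|^2+\frac{\lambda^2}{K-\lambda}\langle\xi,e\rangle^2\;\leq\;\frac{\lambda}{1-\lambda/K}\,|\xi|^2 .
    \end{align*}
    By the min-max principle, $\lambda_{k+1}(X)-2A\leq f(1/K)$, where $f(\sigma):=\lambda/(1-\sigma\lambda)$. The function $f$ is smooth on $[0,1/K]$, with $f(0)=\lambda$ and $f'=f^2$. Hence
    \[
        (\arctan f)'=\frac{f^2}{1+f^2}\leq1 ,
    \]
    and integrating over $[0,1/K]$ proves \eqref{eq-interlace}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-twopoint}]
    Let $W$ and $\psi$ be as in \eqref{eq-barrier}. By the choice of $L$, on $[0,\rho]$ we have
    \[
        0\leq\psi(t)\leq Lt,\qquad |\psi'|\leq L,\qquad \psi''=-K,\qquad\psi(\rho)=a .
    \]
    Consider $\Psi(x,y):=u(x)-u(y)-W(x,y)$ on the compact set where $|x-x_0|\leq R$ and $|x-y|\leq\rho$. By assumption $\Psi(x_0,y_0)>0$. On the other hand:
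    \begin{itemize}
        \item if $|x-x_0|=R$, then $\Psi\leq a-AR^2\leq0$;
        \item if $|x-y|=\rho$, then $\Psi\leq a-\psi(\rho)=0$;
        \item if $x=y$, then $\Psi\leq0$.
    \end{itemize}
    So the maximum is attained at an interior point $(x,y)$ with $x\neq y$, near which $W$ is smooth.

    Put $e:=(x-y)/|x-y|$ and $p:=\psi'(|x-y|)e$. Then $D_xW=p+2A(x-x_0)$ and $-D_yW=p$. Moving $(x,y)$ in the direction $(\eta+te,\eta)$ changes $|x-y|$ linearly at rate $t$, so
    \[
        D^2W[(\eta+te,\eta)]=2A|\eta+te|^2-Kt^2 .
    \]
    Take $X,Y$ from Theorem \ref{thm-sums}, with $n\delta=1/(K-2A)$. By \eqref{eq-sums}, the matrices $X-\delta I$ and $Y+\delta I$ satisfy \eqref{eq-matrix}, and we apply Lemma \ref{lem-split} to them. Passing back to $X$ and $Y$ changes each value of $F$ by at most $n\delta$, which gives \eqref{eq-split}.
\end{proof}

\section{Interior Gradient Estimates}\label{sec-estimates}

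We now combine Proposition \ref{prop-twopoint} with the equations. Recall that a function on a ball is $L$-Lipschitz provided that $u(x_0)-u(y_0)\leq L|x_0-y_0|$ for all ordered pairs at distance at most $\rho$, as one sees by subdividing segments.

\subsection{Almost-Calibrated Graphs}

\begin{proof}[Proof of Theorem \ref{thm-estimate}]
    Choose $A\in(a,A_*)$, and then $r\in(0,\frac12)$ so small that $R:=1-2r$ satisfies $a\leq AR^2$. Let $\varepsilon$ be given by Proposition \ref{prop-jump} d), and choose $K>2A$ so large that $\kappa\leq\varepsilon$. These choices depend only on $n$, $\theta_\pm$ and $a$.

    Let $x_0\in B_r$, so that $\overline B_{R+\rho}(x_0)\subset B_1$. Suppose that $u(x_0)-u(y_0)>L|x_0-y_0|$ for some $y_0\in\overline B_\rho(x_0)$. Proposition \ref{prop-twopoint} then provides $X$, $Y$ and $\beta$ satisfying \eqref{eq-split}. By \eqref{eq-ac} we have $F(X)\geq\theta_-$ and $F(Y)\leq\theta_+$. Hence $\beta$ satisfies \eqref{eq-almostjump}, which is impossible. We conclude that $\Lip(u;B_r)\leq L=a/\rho+K\rho/2$.
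\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} a)]
    Let $\overline B_\sigma(x_*)\subset\Omega$. The function $\sigma^{-2}u(x_*+\sigma x)$ satisfies \eqref{eq-ac} and is uniformly continuous on $B_1$. By Proposition \ref{prop-jump} a) we may fix $a\in(0,A_*)$, and then \eqref{eq-smallosc} holds for all small $\rho$. Theorem \ref{thm-estimate} shows that $u$ is Lipschitz near $x_*$.
\end{proof}

\subsection{Prescribed Lagrangian Angle}

\begin{proof}[Proof of Theorem \ref{thm-main} b)]
    Let $\overline B_{3R}(x_*)\subset\Omega$, and let $m$ be the function in \eqref{eq-admissible} for the graph of $u$ over this ball. Fix $\sigma>0$ with $m(\sigma)\leq1$. Choose $A>0$ small and then $K>2A$ large, so that
    \begin{equation}\label{eq-choice}
        2(n-1)\arctan A\leq1,\qquad 2\kappa\leq1,
    \end{equation}
    and also $2AR\leq\sigma/4$. Set $a:=\min\{AR^2,\sigma/8\}$. Finally, choose $\rho\leq R$ so small that $\rho+K\rho^2/2\leq\sigma/4$, and that $|u(x)-u(y)|\leq a$ for all $x,y\in\overline B_{3R}(x_*)$ with $|x-y|\leq\rho$.

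    Suppose that $u(x_0)-u(y_0)>L|x_0-y_0|$ for some $x_0\in B_R(x_*)$ and $y_0\in\overline B_\rho(x_0)$. Take the points and jets from Proposition \ref{prop-twopoint}, and write $q:=p+2A(x-x_0)$. Since $\rho L=a+K\rho^2/2$,
    \[
        |x-y|(1+|p|)+|u(x)-u(y)|+|q-p|\leq\rho+\tfrac12K\rho^2+2a+2AR\leq\sigma .
    \]
    The equation therefore gives
    \[
        F(Y)-F(X)\leq\theta(y,u(y),p)-\theta(x,u(x),q)\leq m(\sigma)\leq1 .
    \]
    But \eqref{eq-gap} and \eqref{eq-choice} give $F(Y)-F(X)\geq\pi-2>1$. This contradiction shows that $u$ is $L$-Lipschitz on $B_R(x_*)$.
\end{proof}

\subsection{Lagrangian Mean Curvature Flow}

\begin{theorem}\label{thm-flow}
    Let $u\in C(\Omega\times(0,T))$ be a viscosity solution of $\partial_tu=F(D^2u)$. Then every point of $\Omega\times(0,T)$ has a neighbourhood on which $u$ is Lipschitz in $x$, uniformly in $t$.
\end{theorem}

\begin{proof}
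    Fix a cylinder $\overline B_{3R}(x_*)\times[t_*-2S,t_*+2S]$ in the domain. Choose $A$ and $K$ satisfying \eqref{eq-choice}, and set $a:=\min\{AR^2,S/2\}$. Choose $\rho\leq R$ so that $|u(x,t)-u(y,t)|\leq a$ in the cylinder whenever $|x-y|\leq\rho$, and set $L:=a/\rho+K\rho/2$.

    Let $x_0\in B_R(x_*)$ and $|t_0-t_*|<S$. Suppose that $u(x_0,t_0)-u(y_0,t_0)>L|x_0-y_0|$ for some $y_0\in\overline B_\rho(x_0)$. Then the function
    \[
        u(x,t)-u(y,t)-W(x,y)-\frac{(t-t_0)^2}{2S}
    \]
    has a positive maximum on the set where $|x-x_0|\leq R$, $|x-y|\leq\rho$ and $|t-t_0|\leq S$. It is nonpositive when $|t-t_0|=S$, and also in the three cases listed in the proof of Proposition \ref{prop-twopoint}. The maximum is therefore interior, with $x\neq y$.

    The parabolic part of Theorem \ref{thm-sums} provides $X,Y$ with $F(X)-F(Y)\geq(t-t_0)/S\geq-1$. As before, \eqref{eq-sums} and Lemma \ref{lem-split} give \eqref{eq-gap}, so $F(Y)-F(X)\geq\pi-2>1$. This is a contradiction.
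\end{proof}

\section{Sharpness of the Critical Jump}\label{sec-sharp}

Finally, we prove Theorem \ref{thm-sharp}. The finiteness of $A_*$ is Proposition \ref{prop-jump} c). In both parts we solve the Dirichlet problem with a steep transition in the boundary data, and use a barrier to show that the transition persists in the interior.

\subsection{Phase Zero, at the Threshold}

Let $\Theta=0$. Then $\varphi_\pm=\pm\frac{\pi}{2(n-1)}$, and $A_*=\tan\varphi_+$ by Proposition \ref{prop-jump} a). The interval in Proposition \ref{prop-model} is $I_\mu=(-b,b)$ for some $b\in(0,\infty]$. If $b$ is finite, we extend $\varphi$ continuously to $\R$ by setting $\varphi(s):=\varphi_\pm$ for $\pm s\geq b$.

\begin{proof}[Proof of Theorem \ref{thm-sharp} b)]
    Let $u_\mu$ be the solution in $B_1$ with boundary values
    \[
        g_\mu(x):=\tfrac12\tan\varphi(x_n)\,|x'|^2 .
    \]
    Constants are solutions and $|g_\mu|\leq A_*/2$, so $\osc_{B_1}u_\mu\leq A_*$. Since $F$ is odd and $g_\mu$ is odd in $x_n$, uniqueness shows that $u_\mu$ is odd in $x_n$. In particular $u_\mu(x',0)=0$.

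    We claim that $u_\mu\geq U_\mu$ on $D:=B_1\cap\{0<x_n<b\}$. For $\varepsilon>0$ let $w:=U_\mu+\varepsilon(|x|^2-1)$, so that $F(D^2w)>0$. Since $h$ is decreasing, $w$ extends continuously to $\overline D$ with values in $[-\infty,\infty)$. Suppose that $w-u_\mu$ has a positive maximum on $\overline D$. We exclude each possible location.
    \begin{itemize}
        \item On $\partial B_1$ we have $w=U_\mu\leq g_\mu$, because $h\leq0$ for $x_n\geq0$.
        \item On $\{x_n=0\}$ we have $w\leq0=u_\mu$.
        \item At a maximum in $D$, a vertical translate of $w$ would touch $u_\mu$ from below, forcing $F(D^2w)\leq0$.
        \item Consider a point of $B_1\cap\{x_n=b\}$ at which $w$ is finite. As $x_n\uparrow b$ we have $\ell\to\infty$, so
        \[
            \partial_nU_\mu=\frac{|x'|^2}{2\ell^2\cos^2\varphi}-\frac{\ell^2}{2}\longrightarrow-\infty .
        \]
        By Theorem \ref{thm-main}, $u_\mu$ is Lipschitz near this point. Decreasing $x_n$ slightly therefore increases $w-u_\mu$.
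    \end{itemize}
    Thus $w\leq u_\mu$, and letting $\varepsilon\to0$ proves the claim.

    Now fix $\varphi_0\in(0,\varphi_+)$ and put $s_\mu:=s(\varphi_0)$. By Remark \ref{rem-layer}, $s_\mu\to0$ and $h(s_\mu)\to0$ as $\mu\to0$. For $0<|x'|<1$ the claim gives
    \[
        \liminf_{\mu\to0}\big(u_\mu(x',s_\mu)-u_\mu(x',0)\big)\geq\tfrac12\tan\varphi_0\,|x'|^2>0 .
    \]
    So the family is not equicontinuous at any such point $(x',0)$.
\end{proof}

\subsection{General Subcritical Phase}

Above the threshold, the two limiting faces of the transition layer can be replaced by quadratic barriers.

\begin{proof}[Proof of Theorem \ref{thm-sharp} a)]
    Since $a>A_*$, there exist $A<a$ and $y_1,\ldots,y_{n-1}$ satisfying \eqref{eq-jump} with $\theta_\pm=\Theta$. Set $c:=(a-A)/3$ and $Q(x'):=\frac12\sum_k y_kx_k^2$. Let $\chi:\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For $j\geq3$, let $u_j$ be the solution in $B_1$ with boundary values
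    \[
        g_j(x):=Q(x')+\big(A|x'|^2+c\big)\chi(jx_n).
    \]

    Consider the quadratic polynomials
    \[
        v^+:=Q+A|x'|^2+c-a(jx_n-2)^2,\qquad v^-:=Q+a(jx_n+2)^2 .
    \]
    By \eqref{eq-jump} we have $F(D^2v^+)>\Theta>F(D^2v^-)$. On $\partial B_1$, the inequality $v^+\leq g_j$ is clear where $jx_n\geq1$, and elsewhere $v^+\leq Q+A+c-a\leq g_j$. Similarly $g_j\leq v^-$. Hence $v^+\leq u_j\leq v^-$ in $B_1$, and so
    \[
        u_j(0,2/j)\geq c,\qquad u_j(0,-2/j)\leq0 .
    \]
    The sequence is therefore not equicontinuous at $0$.

    It remains to prove boundedness and \eqref{eq-smallosc}. The constants $C_i$ below are independent of $j$. For $x,z\in\partial B_1$ we have $|x-z|^2=2(1-x\cdot z)$, so
    \[
        |g_j(x)-g_j(z)|\leq A+c+C_1|x-z|\leq A+2c+C_2(1-x\cdot z).
    \]
    Choose $N$ with $n\arctan(2N)>|\Theta|$. For fixed $z\in\partial B_1$, the functions
    \[
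        g_j(z)\pm\big(A+2c+C_2(1-x\cdot z)+N(1-|x|^2)\big)
    \]
    are then a supersolution and a subsolution respectively, and they enclose $g_j$ on $\partial B_1$. It follows that
    \begin{equation}\label{eq-boundary}
        |u_j(x)-u_j(z)|\leq A+2c+C_3|x-z|\quad\text{for }x\in\overline B_1,\ z\in\partial B_1 .
    \end{equation}
    In particular, the sequence is bounded.

    For $v\in\R^n$, both $u_j(\cdot+v)$ and $u_j$ are solutions on $B_1\cap(B_1-v)$. At each boundary point $x$ of this set, one of $x$ and $x+v$ lies on $\partial B_1$. By Theorem \ref{thm-dirichlet} and \eqref{eq-boundary},
    \[
        |u_j(x+v)-u_j(x)|\leq A+2c+C_3|v|
    \]
    throughout the set. Since $A+3c=a$, condition \eqref{eq-smallosc} holds with $\rho:=c/C_3$.
\end{proof}

\begin{remark}
    The solutions constructed in this section are locally Lipschitz by Theorem \ref{thm-main}, but we do not claim that they are smooth. For $n=3$ and $\Theta=0$, the saddles of Example \ref{ex-zero} show that the threshold is also sharp among smooth solutions. We do not know whether this remains true for $n\geq4$.
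\end{remark}

\end{document}
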